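\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\N{\mathbb{N}}\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}
\def\A{\mathcal{A}}\def\C{\mathcal{C}}\def\f{\mathbf{f}}
\def\ii{\mathbf{i}}\def\jj{\mathbf{j}}
\def\a{\alpha}\def\b{\beta}\def\ga{\gamma}\def\la{\lambda}
\def\n{\mathfrak{n}}\def\rr{\mathfrak{r}}
\def\pD{\bar\Delta}\def\pN{\bar\nabla}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{CoInd}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\kpf}{kpf}
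\DeclareMathOperator{\mult}{mult}\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\id}{id}

\title[KLR algebras of arbitrary type]{Standard and Simple Representations of Khovanov-Lauda-Rouquier algebras: Arbitrary Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Khovanov-Lauda-Rouquier algebra of any symmetrizable type, over any field, is stratified with respect to every convex order. Its standard representations categorify a PBW basis. We classify its simple representations in terms of cuspidal ones and determine its global dimension.
\end{abstract}
\maketitle

\section{Introduction}

The algebras $R(\nu)$ of Khovanov and Lauda \cite{KL1,KL2} and Rouquier \cite{R1}, called KLR algebras below, categorify half of the quantum group of a symmetrizable Kac-Moody algebra. In finite type, McNamara \cite{M1} attached to each convex order a family of cuspidal representations. Their ordered products categorify the dual PBW basis, and the heads of these products are the simple representations. He also showed that $R(\nu)$ has global dimension $|\nu|$. The accompanying theory of standard modules is due to Kato \cite{Ka} and to Brundan, Kleshchev and McNamara \cite{BKM}.

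Much of this has since been extended. Tingley and Webster \cite{TW} reduced the classification of simple representations, in every type, to that of the semicuspidal ones. Beyond affine type they left the latter undescribed. Affine types were studied in \cite{K1,M2,KM1,KM2}, and a related stratification for steadied quotients in finite and affine type appears in \cite{MW}. The strongest homological results we know are Murata's \cite{Mu1}. He stratifies $R(\nu)$ for every convex order in affine type. In general type he obtains a stratification from each reduced word for a Weyl group element $w$. There the roots that are not inversions of $w$, including all imaginary roots, are treated as a single block.

Our main theorem, Theorem \ref{main}, removes the restrictions on the type and on the order. For any Cartan datum, field, parameters and convex preorder, the projective modules are filtered by standard modules, BGG reciprocity holds, and the standard modules categorify a PBW basis. The proof is a short depth argument. It uses no geometry, reflection functors, determinantial modules or case analysis.

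Theorem \ref{simples} then describes the simple semicuspidal representations along the ray through any root $\a$. They are the powers of one cuspidal representation if $\a\cdot\a>0$. They are indexed by \emph{words} in the cuspidal representations if $\a\cdot\a<0$. If $\a\cdot\a=0$ they are governed by Iwahori-Hecke algebras, one family for each cuspidal representation. The first case was known for finite and affine types and for the inversions of a reduced word \cite{BKM,Mu1}. The third extends the imaginary Schur-Weyl dualities of \cite{KM1,Mu2}, which concern the cuspidal representations of weight $\delta$ in untwisted affine type. As in \cite{M1}, the cuspidal representations are characterised rather than written down. We also do not compute the Hecke parameters.

Finally, Theorem \ref{gldim} gives the global dimension of every KLR algebra. It is infinite if $\nu-\b\in\N I$ for some positive imaginary root $\b$, and it is $|\nu|$ otherwise. It was known that the global dimension is finite for all $\nu$ only in finite type \cite{K3}.

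We borrow several ideas. The intertwiners and their normalisation come from \cite{KKK}, and injectivity of R-matrices is also central to \cite{Mu1}. Equation (\ref{HN}) is a Harder-Narasimhan recursion in the spirit of \cite{Re}. The argument for Lemma \ref{commute} is familiar from \cite{SV}. The last step in the isotropic case follows modular Harish-Chandra theory \cite{GHM}.

\section{Preliminaries}

\subsection{The Root System}

Let $(I,\cdot)$ be any Cartan datum with $I$ finite, and put $a_{ij}=2i\cdot j/i\cdot i$. Let $\Phi^+\subset\N I$ be the set of positive roots of the associated Kac-Moody algebra, and write $|\nu|$ for the height of $\nu\in\N I$. A real root $\a$ has $\a\cdot\a>0$, has multiplicity one and is the only root on its ray. An imaginary root has $\a\cdot\a\leq0$. See \cite[Ch.~5]{Kac}.

A total preorder $\preceq$ on $\Phi^+$ is \emph{convex} if the following holds for each equivalence class $c$ and each bound on the height. There is a linear function $\theta\colon\R I\to\R$ which, on the roots within that bound, is negative below $c$, zero on $c$ and positive above $c$. We call such a $\theta$ \emph{adapted} to $c$. The bound is always taken to exceed the heights of the weights under discussion. By \cite[Lemma 1.10]{TW} this is the notion of convexity used there.

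A \emph{convex order} is a convex preorder in which each class lies on a single ray. For example, one may order the roots by $\theta(\a)/|\a|$ for a generic $\theta$. In finite type the convex orders are those given by reduced words for $w_0$.

Fix a convex preorder. Let $\N c$ be the monoid generated by a class $c$. The monoids of distinct classes meet only in $0$. Let $\kpf(\nu)$ be the Kostant partition function, with roots counted with multiplicity, and let $\kpf_c(\nu)$ count the partitions that use only roots in $c$.

A \emph{type} of weight $\nu$ is a sequence $\pi=(\nu_1,\ldots,\nu_m)$ with sum $\nu$, where $0\neq\nu_j\in\N c_j$ and $c_1\prec\cdots\prec c_m$. Let $\pi_{\preceq c}$ be the sum of the $\nu_j$ with $c_j\preceq c$. Let $U_c$ be the set of linear functions that are negative on the roots $\preceq c$ and positive on the roots $\succ c$, among roots of height at most $|\nu|$. This set is open. It is nonempty, since we may subtract a small multiple of the height from an adapted function. For types of weight $\nu$ we define
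\[
\sigma\leq\pi\quad\Longleftrightarrow\quad\theta(\sigma_{\preceq c})\geq\theta(\pi_{\preceq c})\ \text{ for all $c$ and all $\theta\in U_c$}.
\]
Since each $U_c$ is open and nonempty, this is a partial order. For $\theta\in U_c$ we have $\theta(\pi_{\preceq c})=\sum_j\min(0,\theta(\nu_j))$. Hence the one-part type $(\nu)$, when it exists, is the minimum.

\subsection{The Quantum Group}

Let $\f$ be Lusztig's algebra over $\Q(q)$ \cite{L}, where $q$ is his $v^{-1}$. It has generators $E_i$, a twisted coproduct $r$, and a nondegenerate symmetric form with
\[
(E_i,E_i)=(1-q^{i\cdot i})^{-1},\qquad(xy,z)=(x\otimes y,r(z)).
\]
Put $\A=\Z[q,q^{-1}]$. Let $\f_\A$ be the divided power form and let $\f_\A^*\subset\f$ be its dual lattice. We use the following part of \cite[Theorem 14.2.3]{L}.

\begin{theorem}\label{canonical}
Each weight space of $\f_\A$ has a bar-invariant $\A$-basis whose Gram matrix has entries in $\Z[[q]]$ and is the identity modulo $q$.
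\end{theorem}

Looking at the term of lowest order shows that $(z,z)\neq0$ for every nonzero $z\in\f$.

\subsection{KLR Algebras}

Let $k$ be a field. Choose polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$ over $k$ with $Q_{ii}=0$. For $i\neq j$ we require that $Q_{ij}$ is homogeneous of degree $-2i\cdot j$ when $\deg u=i\cdot i$ and $\deg v=j\cdot j$, and that
\begin{equation}\label{extreme}
Q_{ij}(u,0)\in k^\times u^{-a_{ij}}.
\end{equation}
Let $n=|\nu|$. The algebra $R(\nu)$ is generated by orthogonal idempotents $e_\ii$ with sum $1$, indexed by the words $\ii=(i_1,\ldots,i_n)$ of weight $\nu$, together with $y_1,\ldots,y_n$ and $\phi_1,\ldots,\phi_{n-1}$. The $y_a$ commute with each other and with the $e_\ii$. The other relations are
\begin{gather*}
\phi_ae_\ii=e_{s_a\ii}\phi_a,\qquad\phi_a\phi_b=\phi_b\phi_a\ \ (|a-b|>1),\qquad\phi_a^2e_\ii=Q_{i_ai_{a+1}}(y_a,y_{a+1})e_\ii,\\
(\phi_ay_b-y_{s_a(b)}\phi_a)e_\ii=\delta_{i_ai_{a+1}}(\delta_{b,a+1}-\delta_{b,a})e_\ii,\\
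(\phi_{a+1}\phi_a\phi_{a+1}-\phi_a\phi_{a+1}\phi_a)e_\ii=\delta_{i_ai_{a+2}}\frac{Q_{i_ai_{a+1}}(y_a,y_{a+1})-Q_{i_ai_{a+1}}(y_{a+2},y_{a+1})}{y_a-y_{a+2}}e_\ii .
\end{gather*}
The grading has $\deg y_ae_\ii=i_a\cdot i_a$ and $\deg\phi_ae_\ii=-i_a\cdot i_{a+1}$. Modules are graded and, unless we say otherwise, finitely generated. We write $qM$ for $M$ shifted up by one degree. The spaces $\Hom$ and $\Ext$ include maps of all degrees. Simple modules are counted up to shift.

The following facts are standard \cite{KL1,KL2,R1}.
\begin{itemize}
\item The elements $\phi_wy_1^{b_1}\cdots y_n^{b_n}e_\ii$ form a basis, for a fixed choice of reduced words. The centre is the ring of $S_n$-invariants in $\bigoplus_\ii k[y_1,\ldots,y_n]e_\ii$, and $R(\nu)$ is a finite module over it.
\item The anti-involution fixing the generators gives a duality $\circledast$ on finite dimensional modules. Simple modules are finite dimensional and absolutely irreducible, and each has a unique self-dual shift. There are $\kpf(\nu)$ of them. Their characters $\ch L=\sum_\ii\dim_q(e_\ii L)[\ii]$ are linearly independent.
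\item The Grothendieck groups of projective and of finite dimensional modules are $\f_\A$ and $\f_\A^*$. The classes of the projective covers of the self-dual simple modules form a bar-invariant basis of $\f_\A$, dual to the classes of those simple modules. Its Gram matrix is the graded Cartan matrix.
\end{itemize}

For $i\in I$ let $p_i=\sum_\ii e_\ii\prod_{a:\,i_a=i}y_a$, and let $p=\prod_ip_i=y_1\cdots y_n$. These elements are central. We call a module \emph{torsion free} if $p$ acts injectively on it. In that case every $y_a$ acts injectively. The regular module is torsion free.

\subsection{Induction and Restriction}

For a sequence $\pi=(\nu_1,\ldots,\nu_m)$ with sum $\nu$, let $e_\pi\in R(\nu)$ be the unit of the subalgebra $R_\pi=\bigotimes_jR(\nu_j)$. Then $R(\nu)e_\pi$ is a free right $R_\pi$-module of finite rank. The functor $\Res_\pi M=e_\pi M$ has a left adjoint $\Ind_\pi$ and a right adjoint $\Coind_\pi$. All three are exact, and both adjunctions hold for $\Ext$ groups. On Grothendieck groups, $\Ind$ and $\Res$ give the product and $r$.

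We write $M_1\circ\cdots\circ M_m=\Ind_\pi(M_1\boxtimes\cdots\boxtimes M_m)$. By \cite[Theorem 2.2]{LV}, which holds for all our modules as noted in \cite[\S2.2]{MT}, there is an isomorphism up to shift
\begin{equation}\label{coind}
\Coind_\pi(M_1\boxtimes\cdots\boxtimes M_m)\cong M_m\circ\cdots\circ M_1 .
\end{equation}
For finite dimensional $N$ we have $(\Ind_\pi N)^\circledast\cong\Coind_\pi(N^\circledast)$.

The module $\Res_{\ga_1,\ldots,\ga_l}\Ind_{\nu_1,\ldots,\nu_m}M$ has a Mackey filtration \cite[Proposition 2.18]{KL1}. Its layers are indexed by the matrices $(\nu_{ab})$ over $\N I$ with row sums $\nu_a$ and column sums $\ga_b$. To form a layer, one restricts $M$ to the blocks $\nu_{ab}$, regroups the blocks by columns and induces. The layer is shifted by $-\b\cdot\b'$ for each pair of blocks $\b,\b'$ that cross.

Define the intertwiners by $g_ae_\ii=\phi_ae_\ii$ if $i_a\neq i_{a+1}$, and $g_ae_\ii=(\phi_a(y_a-y_{a+1})+1)e_\ii$ otherwise. By \cite[\S1.3]{KKK} they satisfy the braid relations and
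\begin{equation}\label{intertwiner}
g_ay_b=y_{s_a(b)}g_a,\qquad g_a^2e_\ii=\bigl(Q_{i_ai_{a+1}}(y_a,y_{a+1})+\delta_{i_ai_{a+1}}\bigr)e_\ii .
\end{equation}
Let $w$ reverse the order of the blocks of $\pi$, preserving the order within each block. Then
\begin{equation}\label{resultant}
\rr_\pi:=g_{w^{-1}}g_we_\pi=\sum_\ii e_\ii e_\pi\prod Q_{i_ai_b}(y_a,y_b),
\end{equation}
where the product runs over the $a<b$ that lie in different blocks and have $i_a\neq i_b$. This element is central in $R_\pi$.

For two blocks, the formula $u\boxtimes x\mapsto g_w(x\boxtimes u)$ defines a homogeneous homomorphism
\[
G_{M,X}\colon M\circ X\to X\circ M
\]
\cite[\S1.3]{KKK}. It is natural in $M$ and $X$, and $G_{M\circ M',X}=(G_{M,X}\circ\id)(\id\circ\,G_{M',X})$. The composite $G_{X,M}G_{M,X}$ is induced by the action of $\rr_\pi$ on $M\boxtimes X$.

\section{Standard Representations}

Let $\nu\in\N c$. An $R(\nu)$-module $M$ is \emph{semicuspidal} if, whenever $\Res_{\b,\ga}M\neq0$, the weight $\b$ is a sum of roots $\succeq c$ and $\ga$ is a sum of roots $\preceq c$. These are the modules over the quotient $C(\nu)$ of $R(\nu)$ by all the other idempotents $e_{\b,\ga}$. For a type $\pi$ put $C_\pi=\bigotimes_jC(\nu_j)$. For a simple semicuspidal $L$ of weight $\nu$, let $\hat L$ be its projective cover over $C(\nu)$.

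Let $\Lambda(\nu)$ be the set of sequences $\la=(L_1,\ldots,L_m)$ of self-dual simple semicuspidal modules whose weights form a type $\pi(\la)$ of weight $\nu$. Put
\[
\Delta(\la)=\hat L_1\circ\cdots\circ\hat L_m,\qquad\pD(\la)=L_1\circ\cdots\circ L_m,\qquad\pN(\la)=\pD(\la)^\circledast .
\]
Number the types of weight $\nu$ as $\pi_1,\ldots,\pi_t$, so that $\pi_s>\pi_{s'}$ implies $s<s'$. Let $J_s$ be the two-sided ideal generated by $e_{\pi_1},\ldots,e_{\pi_s}$, with $J_0=0$.

We can now state our main theorem. The classification in its first part is due to Tingley and Webster \cite[Theorem 2.19]{TW}.

\begin{theorem}\label{main}
The following hold for every KLR algebra $R=R(\nu)$ and every convex preorder.
\begin{enumerate}
\item Each $\pD(\la)$ has a self-dual simple head $L(\la)$, and this gives every simple $R$-module exactly once. The graded multiplicity $d_{\la\mu}=[\pD(\la):L(\mu)]_q$ equals $\delta_{\la\mu}$ unless $\pi(\mu)<\pi(\la)$.
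\item If $\nu\in\N c$ for some class $c$, then $C(\nu)$ is torsion free.
\item We have $J_t=R$. For $\pi=\pi_s$ there is a bimodule isomorphism
\[
J_s/J_{s-1}\cong Re_\pi\otimes_{R_\pi}C_\pi\otimes_{R_\pi}e_\pi R .
\]
\item For a $C_\pi$-module $M$, a $C_\sigma$-module $N$ and all $i\geq0$,
\[
\Ext^i_R(\Ind_\pi M,\Coind_\sigma N)\cong\begin{cases}\Ext^i_{C_\pi}(M,N)&\text{if }\pi=\sigma,\\0&\text{otherwise.}\end{cases}
\]
\item Each $\Delta(\la)$ has finite projective dimension. The projective cover $P(\mu)$ of $L(\mu)$ has a finite filtration by shifts of the $\Delta(\la)$, in which $\Delta(\la)$ has graded multiplicity $d_{\la\mu}$.
\item The classes $[\Delta(\la)]$ form an $\A$-basis of the weight $\nu$ part of $\f_\A$. The classes $[\pD(\la)]$ form the dual basis of $\f_\A^*$.
\end{enumerate}
\end{theorem}

Thus $R$ is stratified in the sense of \cite{K2}. The basis in (6) consists of the ordered products of the root vectors $[\hat L]$. In finite type it is Lusztig's PBW basis \cite{M1,BKM}. In symmetric type, in characteristic zero and with the geometric choice of $Q_{ij}$, the $[P(\mu)]$ form the canonical basis \cite{VV,R2}. So in every symmetric Kac-Moody type and for every convex order, the canonical basis expands positively and unitriangularly in the basis of (6).

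We take one result from \cite{TW}, where the opposite convention for the order is used. Given a linear function $\theta$, the \emph{slope} of a nonzero $\b\in\N I$ is $\theta(\b)/|\b|$. Call a simple module $L$ of weight $\nu$ \emph{semistable} if every $\b\neq0$ with $\Res_{\b,\nu-\b}L\neq0$ has slope at least that of $\nu$.

\begin{theorem}[{\cite[Theorem 2.4, Corollary 2.12]{TW}}]\label{tw}
Every simple module is a quotient of a product of semistable simple modules of strictly increasing slopes. The number of semistable simple modules of weight $\nu$ is the number of Kostant partitions of $\nu$ into roots having the same slope as $\nu$.
\end{theorem}

\begin{lemma}\label{semicuspidal}
Let $\nu\in\N c$ and let $\theta$ be adapted to $c$.
\begin{enumerate}
\item An $R(\nu)$-module $M$ is semicuspidal if and only if $\theta(\b)\geq0$ whenever $\Res_{\b,\ga}M\neq0$. There are $\kpf_c(\nu)$ simple semicuspidal modules of weight $\nu$.
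\item Let $M_1,\ldots,M_m$ be semicuspidal for $c$, and let $\ga_1,\ldots,\ga_l\in\N c$. Then $M=M_1\circ\cdots\circ M_m$ is semicuspidal, and $\Res_{\ga_1,\ldots,\ga_l}M$ is a module over $\bigotimes_bC(\ga_b)$. In each of its nonzero Mackey layers, the sums $\sum_{b\leq s}\nu_{ab}$ and $\sum_{b>s}\nu_{ab}$ lie in $\N c$ for all $a$ and $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), a semicuspidal module clearly satisfies the inequalities. For the converse we may assume that $M$ is simple. Let $L'\boxtimes L''$ be a simple subquotient of $\Res_{\b,\ga}M$, and write $L'$ as in Theorem \ref{tw}. By adjunction the weight $\b_1$ of the first factor has $\Res_{\b_1,\nu-\b_1}M\neq0$. So this factor, and hence every factor, has nonnegative slope. The weight of each factor is a sum of roots of that slope, so $\b$ is a sum of roots $\succeq c$. The last factor of $L''$ deals with $\ga$ in the same way. The count now follows from Theorem \ref{tw}.

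The first two claims of (2) follow from (1) and the Mackey filtration. For the third, the numbers $\theta(\sum_{b\leq s}\nu_{ab})$ are nonnegative and their sum over $a$ is zero, so they all vanish. A sum of roots $\succeq c$, or of roots $\preceq c$, on which $\theta$ vanishes lies in $\N c$.
\end{proof}

\begin{lemma}\label{restriction}
Let $M$ be a $C_\pi$-module and $\sigma$ a type. Then $\Res_\sigma\Ind_\pi M=0$ unless $\sigma\leq\pi$, and $\Res_\pi\Ind_\pi M=M$. The same holds for $\Coind_\pi$.
\end{lemma}

\begin{proof}
Take a nonzero Mackey layer $(\nu_{ab})$, a class $c$ and $\theta\in U_c$. Let $\b_a$ be the sum of the $\nu_{ab}$ over those parts $b$ of $\sigma$ whose class is $\preceq c$. Then $\b_a$ is a sum of roots $\succeq c_a$ and $\nu_a-\b_a$ is a sum of roots $\preceq c_a$.

If $c_a\preceq c$, then $\theta(\b_a)\geq\theta(\nu_a)$, with equality only for $\b_a=\nu_a$. If $c_a\succ c$, then $\theta(\b_a)\geq0$, with equality only for $\b_a=0$. Summing over $a$ gives $\theta(\sigma_{\preceq c})\geq\theta(\pi_{\preceq c})$. When $\sigma=\pi$ all the inequalities are equalities, so only the diagonal layer survives. We did not use the order of the factors, so by (\ref{coind}) the argument also applies to $\Coind_\pi$.
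\end{proof}

The next two lemmas contain the main idea.

\begin{lemma}\label{regular}
For $1\leq j\leq m$ let $N_j$ be a graded $R(\nu_j)$-module, not necessarily finitely generated. If all but at most one of them are torsion free, then $\rr_{(\nu_1,\ldots,\nu_m)}$ acts injectively on $N_1\boxtimes\cdots\boxtimes N_m$.
\end{lemma}

\begin{proof}
We work on one word space. There the element (\ref{resultant}) is a product of polynomials, one for each pair of blocks. Given a pair $\{j,l\}$, we may assume that $N_l$ is torsion free. Grade the tensor product by the degree in the factor $N_j$ alone. The lowest component of our polynomial is obtained by setting the variables of block $j$ equal to zero. By (\ref{extreme}) it is a nonzero multiple of a monomial in the variables of block $l$. This component acts injectively, and hence so does the polynomial.
\end{proof}

\begin{lemma}\label{depth}
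Let $\pi=(\nu_1,\ldots,\nu_m)$ be a type with $m\geq2$ such that every $C(\nu_j)$ is torsion free. Let $M$ be an $R$-module with $\Res_\pi M=0$. Then $\Hom_R(M,\Ind_\pi C_\pi)=0$. If also $pM=0$, then $\Ext^1_R(M,\Ind_\pi C_\pi)=0$.
\end{lemma}

\begin{proof}
Let $\pi'$ be $\pi$ reversed. Put $C'=C(\nu_m)\boxtimes\cdots\boxtimes C(\nu_1)$, $M'=\Res_{\pi'}M$ and $\rr=\rr_{\pi'}$. By (\ref{coind}), up to shift,
\[
\Ext^i_R(M,\Ind_\pi C_\pi)\cong\Ext^i_{R_{\pi'}}(M',C').
\]
By (\ref{resultant}) the action of $\rr$ on $M'$ factors through $e_\pi M=0$. By Lemma \ref{regular}, $\rr$ is injective on $C'$. Hence $\Hom(M',C')=0$.

Write $p=p^{(1)}\cdots p^{(m)}$, where $p^{(j)}$ is the product of the variables in block $j$. Each $p^{(j)}$ is injective on $C'$, so $C'/pC'$ is filtered by shifts of the modules $C'/p^{(j)}C'$. Lemma \ref{regular} applies to each of these. Thus $\rr$ is injective on $C'/pC'$, and $\Hom(M',C'/pC')=0$. The exact sequence
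\[
0\to C'\xrightarrow{\ p\ }C'\to C'/pC'\to0
\]
now shows that $p$ acts injectively on $\Ext^1(M',C')$. If $pM=0$, the central element $p$ also acts as zero on this group, so the group vanishes.
\end{proof}

We turn to the parts of Theorem \ref{main}.

\begin{proof}[Proof of (1)]
Put $\pi=\pi(\la)$ and $N=L_1\boxtimes\cdots\boxtimes L_m$. By adjunction, $N$ embeds in the restriction of every nonzero quotient of $\pD(\la)$. By Lemma \ref{restriction}, $\Res_\pi\pD(\la)=N$. So the head $L(\la)$ is simple, $\Res_\pi L(\la)=N$, and $\Res_\pi$ kills all other composition factors. As $N$ is self-dual, so is $L(\la)$.

If a shift of $L(\mu)$ occurs in $\pD(\la)$, then $\pi(\mu)\leq\pi$ by Lemma \ref{restriction}. If equality holds, this factor is the head and $\mu=\la$. In particular the $L(\la)$ are distinct. By Lemma \ref{semicuspidal} there are $\kpf(\nu)$ of them, so they are all the simple modules.
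\end{proof}

\begin{proof}[Proof of (2) and (3)]
We use induction on $|\nu|$. By (1) and Lemma \ref{restriction}, the ideal $J_s$ kills $L(\la)$ exactly when $\pi(\la)$ comes after $\pi_s$ in our numbering. In particular $J_t=R$.

Put $\pi=\pi_s$, $e=e_\pi$ and $A=R/J_{s-1}$. If $L(\la)$ is an $A$-module, then either $eL(\la)=0$ or $\pi(\la)=\pi$. In both cases $eL(\la)$ is a $C_\pi$-module. An idempotent that kills every simple subquotient of a module kills the module. Therefore $eM$ is a $C_\pi$-module for every $A$-module $M$.

By Lemma \ref{restriction}, $\Ind_\pi C_\pi$ is an $A$-module. Both it and $Ae$ represent the functor $M\mapsto eM$ on $A$-modules. Using Lemma \ref{restriction} again, and then the anti-involution, we obtain
\begin{equation}\label{Ae}
Ae\cong Re\otimes_{R_\pi}C_\pi,\qquad eAe\cong C_\pi,\qquad eA\cong C_\pi\otimes_{R_\pi}eR .
\end{equation}
So (3) says that the multiplication map
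\[
Ae\otimes_{eAe}eA\longrightarrow AeA=J_s/J_{s-1}
\]
is injective. If $\pi=(\nu)$, then $e=1$ and there is nothing to prove. Otherwise let $K$ be the kernel. The map becomes an isomorphism after multiplying by $e$ on the left, so $eK=0$. By (\ref{Ae}), $eA$ is a free left $C_\pi$-module of finite rank. Hence the source, as a left module, is a finite sum of shifts of $\Ind_\pi C_\pi$. By induction, Lemma \ref{depth} applies and gives $K=0$. This proves (3).

Now let $\nu\in\N c$. Then $\pi_t=(\nu)$ and $C(\nu)=R/J_{t-1}$. Let $M=\{x\in C(\nu)\mid px=0\}$. We have just shown that $J_{t-1}$ is filtered by shifts of modules $\Ind_\pi C_\pi$ with $\pi\neq(\nu)$, and $\Res_\pi M=0$ for each such $\pi$. So Lemma \ref{depth} gives $\Ext^1_R(M,J_{t-1})=0$. Also $\Hom_R(M,R)=0$, because $R$ is torsion free. Hence $\Hom_R(M,C(\nu))=0$, and so $M=0$.
\end{proof}

\begin{proof}[Proof of (4)]
If $\pi\neq\sigma$, then $\pi\not\leq\sigma$ or $\sigma\not\leq\pi$. Lemma \ref{restriction} and one of the two adjunctions give the vanishing.

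For the case $\pi=\sigma$, put $A_s=R/J_s$. The left $A_{s-1}$-module $J_s/J_{s-1}$ is a sum of shifts of $A_{s-1}e_{\pi_s}$. So it is projective, and it has no nonzero maps to an $A_s$-module. It follows that $\Ext^i_{A_{s-1}}(A_s,X)=0$ for $i>0$ and every $A_s$-module $X$. Thus $\Ext_{A_s}$ and $\Ext_{A_{s-1}}$ agree on $A_s$-modules, and by induction both agree with $\Ext_R$.

Let $\pi=\pi_s$, and keep the notation $A$ and $e$. Both modules in (4) are $A$-modules. By (\ref{Ae}), on $C_\pi$-modules $\Ind_\pi$ is the functor $Ae\otimes_{C_\pi}-$. It is exact and sends projectives to projective $A$-modules. Hence
\[
\Ext^i_A(\Ind_\pi M,\Coind_\pi N)\cong\Ext^i_{C_\pi}(M,e\Coind_\pi N)=\Ext^i_{C_\pi}(M,N).\qedhere
\]
\end{proof}

\begin{proof}[Proof of (5) and (6)]
The $A_{s-1}$-module $A_s$ has projective dimension at most one, so each $A_s$ has finite projective dimension over $R$. The $\Delta(\la)$ with $\pi(\la)=\pi_s$ are, up to shift, the indecomposable summands of $A_{s-1}e_{\pi_s}$. So they have finite projective dimension too. By (3), $J_sP(\mu)/J_{s-1}P(\mu)$ is a sum of shifts of them, which gives the filtration.

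By (4), $\Ext^i_R(\Delta(\kappa),\pN(\la))$ is $k$ in degree zero if $i=0$ and $\kappa=\la$, and is zero otherwise. So the multiplicity of $\Delta(\la)$ in $P(\mu)$ is obtained from $\dim_q\Hom(P(\mu),\pN(\la))=[\pN(\la):L(\mu)]_q$ by inverting $q$. By duality it is $d_{\la\mu}$. We now have
\[
[P(\mu)]=\sum_\la d_{\la\mu}[\Delta(\la)],\qquad[\pD(\la)]=\sum_\mu d_{\la\mu}[L(\mu)].
\]
The matrix $D=(d_{\la\mu})$ is unitriangular, and $[P(\mu)]$ and $[L(\mu)]$ are dual bases. This gives (6).
\end{proof}

\subsection{The Cartan Matrices of the Strata}

For $\nu\in\N c$ let $K_\nu=([\hat L:L']_q)$ be the graded Cartan matrix of $C(\nu)$, indexed by the self-dual simple modules.

\begin{proposition}\label{cartan}
Let $\nu\in\N c$.
\begin{enumerate}
\item The series $\dim_qe_\ii C(\nu)e_\jj$ are rational functions, and they do not depend on $k$ or on the $Q_{ij}$. The entries of $K_\nu$ are rational functions.
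\item $\det K_\nu\in1+q\Z[[q]]$.
\item If $\nu\neq0$ is not a sum of two nonzero elements of $\N c$, then $K_\nu(q^{-1})=-q^{\nu\cdot\nu}K_\nu(q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the quantum shuffle algebra, in which a crossing of the letters $i$ and $j$ contributes $q^{-i\cdot j}$. Thus $\ch(M\circ N)=\ch M\,\ch N$. For a bimodule $B$ put $\ch B=\sum\dim_q(e_\ii Be_\jj)[\ii]\otimes[\jj]$. We work in the algebra $\prod_\nu\mathcal S_\nu\otimes\mathcal S_\nu$ with the factorwise product. Put
\[
\Theta=\sum_{\nu\in\N I}\ch R(\nu),\qquad\Theta_c=\sum_{\nu\in\N c}\ch C(\nu).
\]
Theorem \ref{main}(3) says that
\begin{equation}\label{HN}
\Theta=\prod_c\Theta_c,
\end{equation}
with the classes in increasing order. Each $\nu\neq0$ lies in at most one $\N c$. So, by induction on the height, such an ordered product determines its factors.

Write $E_j=[j]/(1-q^{j\cdot j})$. The basis theorem gives $\Theta=\sum_\jj E_{j_1}\cdots E_{j_n}\otimes[\jj]$, which proves the first claim of (1). The second follows from the independence of characters and the formula
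\begin{equation}\label{chC}
\ch C(\nu)=\sum_{L,L'}[\hat L:L']_q\,\ch L'\otimes\ch L .
\end{equation}

By Theorem \ref{main}(5), the Cartan matrix of $R(\nu)$ is $D^tKD$. Here $K$ is block diagonal, with one block $K_{\nu_1}\otimes\cdots\otimes K_{\nu_m}$ for each type. This Cartan matrix is the Gram matrix of a bar-invariant $\A$-basis. The change of basis to that of Theorem \ref{canonical} has determinant a bar-invariant unit of $\A$, hence $\pm1$. So $\det K\in1+q\Z[[q]]$, and (2) follows by induction on $|\nu|$.

For (3), let the bar denote $q\mapsto q^{-1}$ applied to the coefficients of words. For $x,y\in\mathcal S$ of weights $\b,\ga$ we have $\overline{xy}=q^{\b\cdot\ga}\bar y\bar x$. Hence the map given on $\mathcal S_\nu\otimes\mathcal S_\nu$ by $X^\dagger=q^{-\nu\cdot\nu}\bar X$ is an anti-automorphism. Since $\bar E_j=-q^{j\cdot j}E_j$,
\[
\Theta^\dagger=\sum_\jj(-1)^nq^{-\sum_{a<b}j_a\cdot j_b}E_{j_n}\cdots E_{j_1}\otimes[\jj].
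\]
We claim that $\Theta^\dagger\Theta=1$, which is a form of Lusztig's identity for the quasi-R-matrix \cite[Ch.~4]{L}. The coefficient of $[\jj]$ in the second tensor factor of $\Theta^\dagger\Theta$ is
\[
\sum_{S\subset\{1,\ldots,n\}}\ \prod_{a\in S}\bigl(-q^{-j_a\cdot(j_1+\cdots+j_{a-1})}\bigr)\ \overleftarrow{\prod_{a\in S}}E_{j_a}\ \overrightarrow{\prod_{a\notin S}}E_{j_a},
\]
where the arrows indicate decreasing and increasing order. For $n>0$, adding $1$ to a set $S$ not containing it changes only the sign of the term. This proves the claim.

Applying $\dagger$ and inversion to (\ref{HN}) gives two factorisations of the same element, both in decreasing order. Therefore $\Theta_c^\dagger=\Theta_c^{-1}$. For $\nu$ as in (3), the component of weight $\nu$ of this identity reads $(\ch C(\nu))^\dagger=-\ch C(\nu)$. Now use (\ref{chC}) and the bar-invariance of the $\ch L$.
\end{proof}

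\section{Simple Representations}

Throughout this section $c$ is a class lying on a single ray, and $\a\in c$. A simple semicuspidal module $L$ of nonzero weight is \emph{cuspidal} if $\Res_{\b,\ga}L=0$ for all nonzero $\b,\ga\in\N c$. Let $\C$ be the set of self-dual cuspidal modules of all weights in $\N c$.

Let $H_n(t)$ be the Iwahori-Hecke algebra of $S_n$, with quadratic relation $(T-t)(T+1)=0$. For $t\in k^\times$ its simple modules are indexed by the $\ell$-regular partitions of $n$ \cite{DJ}. Here $\ell\leq\infty$ is minimal such that $1+t+\cdots+t^{\ell-1}=0$.

For a convex order, the next theorem and Theorem \ref{main}(1) together classify all simple representations in terms of cuspidal ones.

\begin{theorem}\label{simples}
\begin{enumerate}
\item Suppose $\a\cdot\a>0$. Then $\C$ consists of one module $S$, of weight $\a$, and $\End(\hat S)=k[z]$ with $\deg z=\a\cdot\a$. The module $S^{\circ n}$ is the only simple semicuspidal module of weight $n\a$. The algebra $C(n\a)$ is Morita equivalent to a polynomial ring in $n$ variables.
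\item Suppose $\a\cdot\a<0$. For every finite sequence $L_1,\ldots,L_m$ in $\C$, the module $L_1\circ\cdots\circ L_m$ has a simple head. This is a bijection from the words in $\C$ to the simple semicuspidal modules.
\item Suppose $\a\cdot\a=0$ and $k$ is algebraically closed. Then $L\circ L'\cong L'\circ L$ for all $L,L'\in\C$. Each $L\in\C$ has a parameter $t_L\in k^\times$ with $\End(L^{\circ n})\cong H_n(t_L)$ for all $n$. Every simple semicuspidal module is a quotient of $L_1^{\circ n_1}\circ\cdots\circ L_r^{\circ n_r}$, with the $L_j\in\C$ distinct, for a unique multiset of cuspidal modules. The simple quotients of this module are in bijection with the simple modules of $\bigotimes_jH_{n_j}(t_{L_j})$.
\end{enumerate}
\end{theorem}

The hypothesis on $k$ in (3) does not affect the classification, since simple modules are absolutely irreducible. Combining (2) with Lemma \ref{semicuspidal}(1) counts the cuspidal modules.

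\begin{corollary}
If $\a\cdot\a<0$, then $\displaystyle 1-\sum_{L\in\C}x^{\wt L}=\prod_{\b\in c}(1-x^\b)^{\mult\b}$.
\end{corollary}

\begin{lemma}\label{HC}
Every simple semicuspidal module is, up to shift, a quotient of a product of elements of $\C$. Let $L_1,\ldots,L_m\in\C$ have weights $\nu_1,\ldots,\nu_m$, and let $\ga_1,\ldots,\ga_l\in\N c$ be nonzero. Then $\Res_{\ga_1,\ldots,\ga_l}(L_1\circ\cdots\circ L_m)$ is zero if $l>m$. If $l=m$, its composition factors are
\[
q^{d(v)}L_{v(1)}\boxtimes\cdots\boxtimes L_{v(m)},\qquad d(v)=-\sum_{a<b,\ v(a)>v(b)}\nu_{v(a)}\cdot\nu_{v(b)},
\]
one for each $v\in S_m$ such that $\nu_{v(b)}=\ga_b$ for all $b$.
\end{lemma}

\begin{proof}
Given a simple semicuspidal module, choose a nonzero restriction of it to as many nonzero blocks from $\N c$ as possible. The factors of a simple submodule of this restriction are cuspidal, and adjunction gives the first claim. By Lemma \ref{semicuspidal}(2), in a nonzero Mackey layer each $L_a$ goes entirely into one block. This gives the other claims.
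\end{proof}

\begin{proof}[Proof of Theorem \ref{simples}(1)]
Put $d=\a\cdot\a$. By Lemma \ref{semicuspidal}, $C(n\a)$ has a unique self-dual simple module $S_{(n)}$. Put $S=S_{(1)}$ and $C=C(\a)$.

We first show that $C/pC$ is finite dimensional. It is finite over the centre of $R(\a)$. So by the Nullstellensatz it suffices to show that the $y_a$ act nilpotently on every finite dimensional ungraded module $M$ over $(C/pC)\otimes\bar k$. Consider a joint generalised eigenspace of the $y_a$ in some $e_\ii M$. Some eigenvalue is zero, since $p=0$. Suppose that another is nonzero. By (\ref{extreme}) and (\ref{intertwiner}), $g_a$ is injective on such a space when exactly one of the eigenvalues of $y_a$ and $y_{a+1}$ is zero. We can therefore move all the zero eigenvalues to the left, or all of them to the right. Thus $e_{\b,\ga}$ and $e_{\ga,\b}$ are both nonzero in $C$, for some nonzero $\b,\ga$ with sum $\a$. This forces $\b\in\N c=\N\a$, which is impossible.

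Let $B=\End(\hat S)$ and $h=\dim_qB=K_\a$. By the last paragraph and Theorem \ref{main}(2), $B$ is free of finite rank over $k[p]$. Hence the expansion of the rational function $h$ in powers of $q^{-1}$ is $-\dim_q(B[p^{-1}]/B)$. By Proposition \ref{cartan}, $h\in1+q\Z[[q]]$ and $-h(q)=q^{-d}h(q^{-1})$. So $B[p^{-1}]/B$ lives in degrees at most $-d$. Consequently $B[p^{-1}]$ is zero in the degrees strictly between $-d$ and $0$, and is $k$ in degree $0$.

Write $\a=\sum_in_ii$. The numbers $(\deg p_i)/d=n_i(i\cdot i)/d$ are the coordinates of $\a^\vee$ in the basis of simple coroots. They are integers with greatest common divisor $1$, since $\a^\vee$ is conjugate to a simple coroot. So some Laurent monomial $z$ in the $p_i$ is a central unit of $B[p^{-1}]$ of degree $d$. It follows that $B[p^{-1}]=k[z^{\pm1}]$ and $B=k[z]$. In particular there is an exact sequence
\begin{equation}\label{koszul}
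0\to q^d\hat S\to\hat S\to S\to0 .
\end{equation}

Now let $n$ be arbitrary, and write $\Res$ for $\Res_{\a,\ldots,\a}$. Put $W=\sum_{v\in S_n}q^{-d\ell(v)}$. By Lemma \ref{semicuspidal}(2), $\hat S^{\circ n}$ is projective over $C(n\a)$, and $\Res\hat S^{\circ n}$ is a sum of shifts of $\hat S^{\boxtimes n}$ with graded multiplicity $W$.

Let $b=[\Res S_{(n)}:S^{\boxtimes n}]_q$, a bar-invariant Laurent polynomial. By adjunction, $\hat S^{\circ n}$ is a sum of shifts of $\hat S_{(n)}$ with graded multiplicity $b$. Computing its endomorphisms in two ways gives
\[
b^2K_{n\a}=W\,(1-q^d)^{-n}.
\]
By Proposition \ref{cartan}(2), the lowest term of $b$ is $q^{-dn(n-1)/4}$. So the exponents of $b$ span an interval of the same length as those of $W$. But $W=b\,[S^{\circ n}:S_{(n)}]_q$. Hence $[S^{\circ n}:S_{(n)}]_q$ is a power of $q$, and $S^{\circ n}$ is simple. It is not cuspidal for $n>1$.

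We also get $b(1)=n!$, so $\Res\hat S_{(n)}$ is a single shift of $\hat S^{\boxtimes n}$. This subspace generates $\hat S_{(n)}$. Therefore $\End(\hat S_{(n)})$ embeds in $k[z]^{\otimes n}$, and is a connected graded commutative algebra. Inducing the $n$th tensor power of (\ref{koszul}) gives a finite projective resolution of $S^{\circ n}$ over $C(n\a)$. So $\End(\hat S_{(n)})$ is a polynomial ring, by Serre's theorem. Its Hilbert series $K_{n\a}$ has a pole of order $n$ at $q=1$, so there are $n$ variables.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simples}(2)]
Here $d(v)>0$ for all $v\neq1$ in Lemma \ref{HC}. So the unshifted module $L_1\boxtimes\cdots\boxtimes L_m$ occurs exactly once in the restriction of $L_1\circ\cdots\circ L_m$. It also occurs in the restriction of every nonzero graded quotient. Hence the head is simple. By Lemma \ref{HC}, every simple semicuspidal module arises in this way.

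Suppose that the head of $L_1\circ\cdots\circ L_m$ is $q^s$ times the head of $L'_1\circ\cdots\circ L'_l$. By Lemma \ref{HC}, $l\leq m$, and by symmetry $l=m$. Moreover $s=d(v)$ for some $v$ with $L'_b=L_{v(b)}$ for all $b$. So $s\geq0$, and by symmetry $s=0$. Thus $v=1$ and the two words agree.
\end{proof}

For the rest of this section, $\a\cdot\a=0$ and $k$ is algebraically closed.

\begin{lemma}\label{commute}
If $M$ and $N$ are semicuspidal for $c$, then $\ch(M\circ N)=\ch(N\circ M)$.
\end{lemma}

\begin{proof}
We may assume that $M$ and $N$ are simple and of nonzero weight, and use induction on the total height. Put $z=[M][N]-[N][M]\in\f$. Let $\b,\ga\in\N c$ be nonzero. The Mackey layers of $\Res_{\b,\ga}(M\circ N)$ and $\Res_{\b,\ga}(N\circ M)$ carry no shifts. By Lemma \ref{semicuspidal}(2) and induction, corresponding layers have the same class. So the $(\b,\ga)$ component of $r(z)$ is zero. Hence $z$ is orthogonal to $[M][N]$ and to $[N][M]$. Thus $(z,z)=0$, and $z=0$ by Theorem \ref{canonical}.
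\end{proof}

\begin{proposition}\label{braiding}
For $L,L'\in\C$ there is an isomorphism $T\colon L\circ L'\to L'\circ L$. If $L=L'$, it can be chosen so that
\begin{equation}\label{leading}
T(u\boxtimes u')\in\phi_w(u'\boxtimes u)+L\boxtimes L,
\end{equation}
where $w$ exchanges the two blocks, and so that $T_1=T\circ\id$ and $T_2=\id\circ\,T$ satisfy $T_1T_2T_1=T_2T_1T_2$ on $L^{\circ3}$.
\end{proposition}

\begin{proof}
Let $L$ and $L'$ have weights $\nu$ and $\nu'$. We may assume $|\nu|\geq|\nu'|$. Put $C=C(\nu')$. For any graded $C$-module $X$, Lemma \ref{semicuspidal}(2) and the cuspidality of $L$ give a decomposition of vector spaces, natural in $X$,
\[
\Res_{\nu,\nu'}(X\circ L)=\phi_w(X\boxtimes L)\oplus F(X).
\]
Here $F(X)$ is the submodule $X\boxtimes L$ if $\nu=\nu'$, and is zero otherwise.

Choose a primitive idempotent $e$ of degree zero in $R(\nu')$ with $eL'=ku_0\neq0$. It kills all other simple modules. By Theorem \ref{main}(2), $Ce$ embeds in the graded module $Y=C[p^{-1}]e$.

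Modulo terms with shorter permutations, $g_w$ equals $\phi_w\prod(y_a-y_b)$. The product is over the positions $a$ in the first block and $b$ in the second that carry the same letter. Central elements of positive degree kill $L$. So on $Y\boxtimes L$ this product acts as $\zeta=\prod_ip_i^{n_i}$ on the factor $Y$, where $\nu=\sum_in_ii$. Define
\[
\rho=G_{L,Y}(\id\circ\,\zeta^{-1})\colon L\circ Y\to Y\circ L .
\]
Then
\begin{equation}\label{rho}
\rho(u\boxtimes x)\in\phi_w(x\boxtimes u)+F(Y).
\end{equation}
The map $\rho$ commutes with the endomorphisms of $Y$. It has degree $-\nu\cdot\nu'=0$, and it is injective by Lemma \ref{regular}.

We claim that there is a finitely generated submodule $X\subset Y$, with a surjection onto a shift of $L'$, such that $\rho(L\circ X)\subset X\circ L$ and $\rho$ descends to a map $T\colon L\circ L'\to L'\circ L$. Granting this, $\rho\colon L\circ X\to X\circ L$ is bijective by Lemma \ref{commute}. So $T$ is surjective, and hence an isomorphism.

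\emph{The case $L\neq L'$.} Take $X=Ce$, and let $X'$ be the kernel of its map onto $L'$. Since $(1\otimes e)F(Y)=0$, formula (\ref{rho}) gives $\rho(u\boxtimes e)=(1\otimes e)\phi_w(e\boxtimes u)\in X\circ L$. Hence $\rho(L\circ X)\subset X\circ L$. By (\ref{rho}), the resulting map $L\boxtimes X'\to\Res_{\nu,\nu'}(L'\circ L)$ lands in $F(L')$. This module is $0$ or $L'\boxtimes L$, and it receives no nonzero map from $L\boxtimes X'$. So $\rho$ descends.

\emph{The case $L=L'$.} Put $B=eCe$, and let $\n$ be the annihilator of $u_0$ in $B$. Then $B=k\oplus\n$, and the degree zero part of $B$ is a finite dimensional local algebra. Multiplying (\ref{rho}) by $e\otimes e$ gives an element $\eta\in B[p^{-1}]$ of degree zero such that
\begin{equation}\label{eta}
\rho(u_0\boxtimes x)=(e\otimes e)\phi_w(x\boxtimes u_0)+\eta x\boxtimes u_0
\end{equation}
for $x=e$. Right multiplication by $x$ is an endomorphism of $Y$, so (\ref{eta}) holds for all $x\in B[p^{-1}]$.

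Let $a\in\n$ be homogeneous. Apply $a\otimes e$ to the case $x=e$ of (\ref{eta}). The left side becomes zero, so $a\eta\boxtimes u_0\in Ce\circ L$. Hence $a\eta\in B$. Applying $e\otimes a$ instead shows that $\rho(u_0\boxtimes a)\in Ce\circ L$. By the case $x=a$ of (\ref{eta}), this gives $\eta a\in B$.

If $a\eta$ or $\eta a$ were not in $\n$, it would be a unit of degree zero. Then $a$ would have degree zero, and so be nilpotent, while having a one-sided inverse. This is impossible. Hence $\n\eta\subset\n$ and $\eta\n\subset\n$.

It follows that $B'=k[\eta]+\n$ is an algebra containing $B$, and that $\n$ is a proper ideal of $B'$. Since $pe\in\n$, we have $B'\subset p^{-1}B$. So $B'/\n$ is a nonzero finite dimensional commutative algebra, concentrated in degree zero. Choose an algebra homomorphism $\chi\colon B'\to k$ that kills $\n$. Put
\[
X=CB'\subset p^{-1}Ce,\qquad X'=\{x\in X\mid eCx\subset\ker\chi\}.
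\]
Then $eX=B'$ and $eX'=\ker\chi$. The module $X/X'$ is generated by the line $e(X/X')$, and every nonzero submodule contains this line. So $X/X'$ is simple, and is a shift of $L$.

The module $L\boxtimes X$ is generated by $u_0\boxtimes B'$, so (\ref{eta}) gives $\rho(L\circ X)\subset X\circ L$. It also gives $\rho(u_0\boxtimes\ker\chi)\subset X'\circ L$. Thus the image of $L\boxtimes X'$ in $\Res_{\nu,\nu}(L\circ L)$ is killed by $e\otimes e$. Both composition factors of that restriction are $L\boxtimes L$, so the image is zero. This proves the claim, and (\ref{leading}) follows from (\ref{rho}).

Finally, on $L\circ L\circ X$ we have
\[
(\rho\circ\id)(\id\circ\,\rho)=G_{L\circ L,Y}(\id\circ\id\circ\,\zeta^{-2}).
\]
By the naturality of $G$ in its first argument, this map intertwines $T\circ\id_X$ with $\id_X\circ\,T$. Passing to the quotient $L$ of $X$ gives $T_1T_2T_1=T_2T_1T_2$.
\end{proof}

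\begin{proof}[Proof of Theorem \ref{simples}(3)]
By adjunction and Lemma \ref{HC}, $\dim\End(L\circ L)\leq2$. The map $T$ is invertible and, by (\ref{leading}), not a scalar. After rescaling it satisfies $(T-t_L)(T+1)=0$ for some $t_L\in k^\times$. Proposition \ref{braiding} then gives a homomorphism $H_n(t_L)\to\End(L^{\circ n})$.

By (\ref{leading}), the standard basis element $T_v$ sends a pure tensor in $L^{\boxtimes n}$ to a nonzero multiple of $\phi_{\tilde v}$ applied to a rearrangement of that tensor, plus terms with shorter permutations. Here $\tilde v$ is a permutation of the blocks, and $v\mapsto\tilde v$ is injective. So the $T_v$ act linearly independently.

Let $X=L_1^{\circ n_1}\circ\cdots\circ L_r^{\circ n_r}$ and $H=\bigotimes_jH_{n_j}(t_{L_j})$. We have an embedding $H\subset\End(X)$. Let $N=L_1^{\boxtimes n_1}\boxtimes\cdots\boxtimes L_r^{\boxtimes n_r}$, and let $e$ be a primitive idempotent of the corresponding subalgebra $R_\pi$ with $eN=kx\neq0$. By Lemma \ref{HC}, $\dim eX=\prod_jn_j!=\dim H$. Since $x$ generates $X$, evaluation at $x$ embeds $\End(X)$ in $eX$. Hence $\End(X)=H$, and $eX=Hx$ is a free $H$-module of rank one.

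The action of $eRe$ on $eX$ commutes with $H$, and $eRe\,x=eX$. So $eRe$ acts through the full commutant $H^{\mathrm{op}}$, and $eX$ is its regular module. The functor $M\mapsto eM$ is a bijection from the simple $R$-modules with $eM\neq0$ to the simple $eRe$-modules.

It sends each simple quotient of $X$ to a simple $H^{\mathrm{op}}$-module. Conversely, let $V\subset eX$ be a maximal submodule. The quotient of $X$ by the largest submodule $X'$ with $eX'\subset V$ is simple, and is sent to $eX/V$. Since $H^{\mathrm{op}}\cong H$, we obtain the stated bijection.

By Lemma \ref{HC} and Proposition \ref{braiding}, every simple semicuspidal module is a quotient of some such $X$. If it is a quotient of two products of cuspidal modules, then Lemma \ref{HC} shows that they have the same number of factors, and then that the factors agree up to order.
\end{proof}

\section{Global Dimension of KLR Algebras}

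\begin{theorem}\label{gldim}
If there is no imaginary root $\b\in\Phi^+$ with $\nu-\b\in\N I$, then the graded algebra $R(\nu)$ has global dimension $|\nu|$. Otherwise its global dimension is infinite.
\end{theorem}

\begin{proof}
Fix a convex order, and write $R=R(\nu)$ and $n=|\nu|$.

Suppose that there is no such $\b$. By Theorem \ref{simples}(1), every $\pD(\la)$ is, up to shift, a product of cuspidal modules $S$ attached to real roots. Each $S$ has finite projective dimension over its KLR algebra, by (\ref{koszul}) and Theorem \ref{main}(5). Hence so does $\pD(\la)$. By Theorem \ref{main}(1) and induction on the type, every simple $R$-module $L$ has finite projective dimension.

This dimension is the largest $i$ with $\Ext^i_R(L,R)\neq0$. By (\ref{coind}), each $Re_\jj$ is coinduced from a polynomial ring in $n$ variables. So $\Ext^i_R(L,R)$ is a sum of shifts of groups
\[
\Ext^i_{k[y_1,\ldots,y_n]}(e_\ii L,\,k[y_1,\ldots,y_n]).
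\]
These vanish for $i\neq n$, because $L$ is finite dimensional. Thus every simple module has projective dimension $n$. Minimal projective resolutions show that the global dimension is the largest projective dimension of a simple module, so it is $n$.

Now let $\b$ be an imaginary root of least height with $\nu-\b\in\N I$, and suppose that $R$ has finite global dimension. Writing $\nu-\b$ as a sum of simple roots gives a type $\pi$ of weight $\nu$ having $\b$ as a part. By Theorem \ref{main}(4) and the K\"unneth formula, $\Ext^i_{C(\b)}(L,L')=0$ for all simple $L,L'$ and all large $i$. So the simple $C(\b)$-modules have finite projective resolutions, and $K_\b^{-1}$ has entries in $\A$. By Proposition \ref{cartan}(2), $f=\det K_\b^{-1}$ is a polynomial in $q$ with constant term $1$.

All roots in the class $c$ of $\b$ are imaginary. By minimality, $\b$ is not a sum of two nonzero elements of $\N c$. Let $m=\mult\b\geq1$, which is the size of $K_\b$. Proposition \ref{cartan}(3) gives
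\[
f(q^{-1})=(-1)^mq^{-m\,\b\cdot\b}f(q).
\]
Comparing lowest terms, $\deg f=m\,\b\cdot\b\leq0$. So $f=1$, and $K_\b$ itself has entries in $\A$. Then $C(\b)$ is nonzero and finite dimensional. The element $p$ has positive degree, so it cannot act injectively on $C(\b)$. This contradicts Theorem \ref{main}(2).
\end{proof}

\begin{thebibliography}{GHM}

\bibitem[BKM]{BKM} J.~Brundan, A.~Kleshchev and P.~J. McNamara. Homological properties of finite-type Khovanov-Lauda-Rouquier algebras. \emph{Duke Math. J.} 163 (2014). arXiv:1210.6900.

\bibitem[DJ]{DJ} R.~Dipper and G.~James. Representations of Hecke algebras of general linear groups. \emph{Proc. London Math. Soc.} 52 (1986).

\bibitem[GHM]{GHM} M.~Geck, G.~Hiss and G.~Malle. Towards a classification of the irreducible representations in non-defining characteristic of a finite group of Lie type. \emph{Math. Z.} 221 (1996).

\bibitem[Kac]{Kac} V.~Kac. \emph{Infinite dimensional Lie algebras}, third edition. Cambridge University Press, 1990.

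\bibitem[KKK]{KKK} S.-J. Kang, M.~Kashiwara and M.~Kim. Symmetric quiver Hecke algebras and R-matrices of quantum affine algebras. \emph{Invent. Math.} 211 (2018).

\bibitem[Ka]{Ka} S.~Kato. Poincar\'e-Birkhoff-Witt bases and Khovanov-Lauda-Rouquier algebras. \emph{Duke Math. J.} 163 (2014).

\bibitem[KL1]{KL1} M.~Khovanov and A.~Lauda. A diagrammatic approach to categorification of quantum groups I. \emph{Represent. Theory} 13 (2009).

\bibitem[KL2]{KL2} M.~Khovanov and A.~Lauda. A diagrammatic approach to categorification of quantum groups II. \emph{Trans. Amer. Math. Soc.} 363 (2011).

\bibitem[K1]{K1} A.~Kleshchev. Cuspidal systems for affine Khovanov-Lauda-Rouquier algebras. \emph{Math. Z.} 276 (2014). arXiv:1210.6556.

\bibitem[K2]{K2} A.~Kleshchev. Affine highest weight categories and affine quasihereditary algebras. \emph{Proc. London Math. Soc.} 110 (2015).

\bibitem[K3]{K3} A.~Kleshchev. Representation theory and cohomology of Khovanov-Lauda-Rouquier algebras. arXiv:1401.6151.

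\bibitem[KM1]{KM1} A.~Kleshchev and R.~Muth. Imaginary Schur-Weyl duality. \emph{Mem. Amer. Math. Soc.} 245 (2017). arXiv:1312.6104.

\bibitem[KM2]{KM2} A.~Kleshchev and R.~Muth. Stratifying KLR algebras of affine ADE types. \emph{J. Algebra} 475 (2017). arXiv:1511.05511.

\bibitem[LV]{LV} A.~Lauda and M.~Vazirani. Crystals from categorified quantum groups. \emph{Adv. Math.} 228 (2011).

\bibitem[L]{L} G.~Lusztig. \emph{Introduction to quantum groups}. Birkh\"auser, 1993.

\bibitem[M1]{M1} P.~J. McNamara. Finite dimensional representations of Khovanov-Lauda-Rouquier algebras I: finite type. arXiv:1207.5860.

\bibitem[M2]{M2} P.~J. McNamara. Representations of Khovanov-Lauda-Rouquier algebras III: symmetric affine type. \emph{Math. Z.} 287 (2017). arXiv:1407.7304.

\bibitem[MT]{MT} P.~J. McNamara and P.~Tingley. Face functors for KLR algebras. \emph{Represent. Theory} 21 (2017). arXiv:1512.04458.

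\bibitem[MW]{MW} D.~Munasinghe and B.~Webster. Steadied Khovanov-Lauda-Rouquier algebras and local models for blocks. arXiv:2503.02212.

\bibitem[Mu1]{Mu1} H.~Murata. Affine highest weight structures on module categories over quiver Hecke algebras. arXiv:2412.12903.

\bibitem[Mu2]{Mu2} H.~Murata. Quantum imaginary Schur-Weyl duality. arXiv:2607.01026.

\bibitem[Re]{Re} M.~Reineke. The Harder-Narasimhan system in quantum groups and cohomology of quiver moduli. \emph{Invent. Math.} 152 (2003).

\bibitem[R1]{R1} R.~Rouquier. 2-Kac-Moody algebras. arXiv:0812.5023.

\bibitem[R2]{R2} R.~Rouquier. Quiver Hecke algebras and 2-Lie algebras. \emph{Algebra Colloq.} 19 (2012).

\bibitem[SV]{SV} B.~Sevenhant and M.~Van den Bergh. A relation between a conjecture of Kac and the structure of the Hall algebra. \emph{J. Pure Appl. Algebra} 160 (2001).

\bibitem[TW]{TW} P.~Tingley and B.~Webster. Mirkovi\'c-Vilonen polytopes and Khovanov-Lauda-Rouquier algebras. \emph{Compos. Math.} 152 (2016). arXiv:1210.6921.

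\bibitem[VV]{VV} M.~Varagnolo and E.~Vasserot. Canonical bases and KLR-algebras. \emph{J. Reine Angew. Math.} 659 (2011).

\end{thebibliography}
\end{document}
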